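\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Weighted edge-colorings and the Chung--Ross conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge-coloring of a multigraph with edge weights in $(0,1]$ is called \emph{feasible} if, at every vertex, the edges of any one color have total weight at most $1$. In 1991, Chung and Ross conjectured that a bipartite multigraph has a feasible coloring with $2m-1$ colors whenever the edges at each vertex can be packed into $m$ unit bins. Khan and Singh showed that $\lceil 2.2223m\rceil$ colors are enough. We reduce this to $(1.6910\ldots+o(1))m$, which proves the conjecture for all sufficiently large $m$.

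We also show that $(2+o(1))n$ colors are enough when the edges at each vertex have total weight at most $n$. Here the constant $2$ is optimal, and it replaces the constant $2.25$ of Feige and Singh. The proofs combine Kempe changes, selected with the local lemma, with a theorem of Chakraborti and Loh on rainbow matchings in multigraphs of bounded degree.
\end{abstract}

\section{Introduction}

\subsection{State of the art}
K\H{o}nig's theorem \cite{Ko} says that a bipartite multigraph of maximum degree $m$ has a proper edge-coloring with $m$ colors. In the theory of switching networks, this is the statement that $m$ middle switches suffice to route any set of calls through a three-stage Clos network whose outer switches have $m$ external links each. When calls use only part of the capacity of a link and may share it, one obtains a common generalization of edge-coloring and bin packing, which is the subject of this paper.

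A \emph{weighted multigraph} is a finite loopless multigraph $G$ together with a function $w:E(G)\to(0,1]$. An edge-coloring of $G$ is \emph{feasible} if, for every vertex $v$ and color $c$, the edges of color $c$ at $v$ have total weight at most $1$. We write $\chi'_w(G)$ for the least number of colors in a feasible coloring. A feasible coloring packs the edges at each vertex into bins of capacity $1$, with one bin per color. The following conjecture asserts that, up to a factor of $2$, these local packing problems are the only obstruction.

\begin{conjecture}[Chung and Ross \cite{CR}]\label{conj:CR}
Let $G$ be a weighted bipartite multigraph in which the edges at each vertex can be packed into $m$ unit bins. Then $\chi'_w(G)\le 2m-1$.
\end{conjecture}

The conjecture holds when all weights are at most $1/2$, by work of Melen and Turner \cite{MT}. For arbitrary weights, Du, Gao, Hwang, and Kim \cite{DGHK} obtained the bound $41m/16+O(1)$. This was lowered to $2.548m+o(m)$ by Correa and Goemans \cite{CG}, and then to $\lceil 2.25m\rceil$ by Feige and Singh \cite{FS}. The best general result that we are aware of is the following.

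\begin{theorem}[Khan and Singh \cite{KS}]
Under the hypothesis of Conjecture~\ref{conj:CR}, we have $\chi'_w(G)\le\lceil 2.2223m\rceil$.
\end{theorem}

More is known when the underlying graph is restricted. Ngo and Vu \cite{NV} proved the bound $2m-1+\lceil (r-1)/2\rceil$ for multigraphs with $r$ vertices on each side, and Sannyasi \cite{Sa} proved the bound $1.693m+12$ for multigraphs whose underlying simple graph is a tree. In the other direction, Ngo and Vu gave examples that need $\lceil 5m/4\rceil$ colors.

One can also weaken the hypothesis and bound only the \emph{weighted degree} of each vertex, that is, the total weight of its edges. This leads to a stronger form of the conjecture (see \cite{CG,FS,KS} for this setting).

\begin{conjecture}\label{conj:strong}
Let $n$ be a positive integer, and let $G$ be a weighted bipartite multigraph with all weighted degrees at most $n$. Then $\chi'_w(G)\le 2n-1$.
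\end{conjecture}

A star with $2n-1$ edges of weight $n/(2n-1)$ shows that this would be tight. The argument of Feige and Singh \cite{FS} applies here and gives $\lceil 2.25n\rceil$, which is the best bound we know of.

\subsection{Main results}
Let $t_1=2$ and $t_{i+1}=t_i^2-t_i+1$, and define
\[
h=\sum_{i\ge1}\frac1{t_i-1}=1+\frac12+\frac16+\frac1{42}+\cdots=1.6910\ldots.
\]
This constant is familiar from the analysis of bin packing algorithms \cite{BC,LL}. Our first result proves Conjecture~\ref{conj:CR} for large $m$, with room to spare.

\begin{theorem}\label{thm:bins}
For every $\eps>0$, there exists $m_0$ such that the following holds for all $m\ge m_0$. If $G$ is a weighted bipartite multigraph in which the edges at each vertex can be packed into $m$ unit bins, then $\chi'_w(G)\le(h+\eps)m$.
\end{theorem}

The threshold $m_0$ does not depend on the number of vertices or on the weights. We have not computed it, and our method says nothing about small $m$. We also do not claim that $h$ is optimal: the best constant lies between $5/4$ and $h$. For weighted degrees we do find the best constant, which establishes Conjecture~\ref{conj:strong} asymptotically.

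\begin{theorem}\label{thm:degree}
For every $\eps>0$, there exists $n_0$ such that the following holds for all $n\ge n_0$. If $G$ is a weighted bipartite multigraph with all weighted degrees at most $n$, then $\chi'_w(G)\le(2+\eps)n$.
\end{theorem}

Both results are short consequences of the next one, in which $G$ need not be bipartite. For a set $L$ of edges, let $b_L(v)$ be the least number of unit bins into which the edges of $L$ at $v$ can be packed.

\begin{theorem}\label{thm:main}
For every $\eps>0$, there exists $K_0$ such that the following holds for all integers $K\ge K_0$. Suppose that the edges of a weighted multigraph $G$ are partitioned into sets $H$ and $L$ such that
\begin{enumerate}[(i)]
\item $H$ has a proper edge-coloring with at most $K$ colors,
\item $d_H(v)+b_L(v)\le K$ for every vertex $v$, and
\item the edges of $L$ between any two vertices have total weight at most $\sqrt K$.
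\end{enumerate}
Then $\chi'_w(G)\le(1+\eps)K$.
\end{theorem}

The case $H=\emptyset$ already gives an asymptotically optimal result: every weighted simple graph whose edges at each vertex fit into $m$ bins has a feasible coloring with $(1+o(1))m$ colors.

Our starting point is the work of Chakraborti and Loh \cite{CL}. Using the nibble together with the local lemma, they showed that a multigraph of any order has a rainbow matching using every color, provided that each color class is slightly larger than the maximum degree and that multiplicities and monochromatic degrees are small. We pack the edges at each vertex separately and give each bin a color. Every edge then needs a place in two bins of the same color, one at each endpoint, and finding such places for all edges at once is a rainbow matching problem of exactly this kind. Heavy parallel classes would violate the multiplicity condition, so we bundle them into the edges of $H$. The main new ingredient is Lemma~\ref{lem:mix}. It rearranges an arbitrary proper edge-coloring of $H$, at no cost in colors, so that the bins at different vertices look independently colored.

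Several other ingredients are borrowed. Packing each parallel class by the harmonic algorithm of Lee and Lee \cite{LL} appears in \cite{Sa}, and our grouping of edges by weight is that of Fernandez de la Vega and Lueker \cite{FL}. Treating large codegrees by a randomized matching and small ones by the nibble is the strategy of Chakraborti, Christoph, Hunter, Montgomery, and Petrov \cite{CCHMP} for transversals in equi-$n$-squares.

\medskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} collects our tools. In Section~\ref{sec:deduce}, we derive Theorems~\ref{thm:bins} and~\ref{thm:degree} from Theorem~\ref{thm:main}, whose proof occupies Section~\ref{sec:main}.

\medskip
\noindent\textbf{Notation.} We write $[k]=\{1,\ldots,k\}$, and $\log$ denotes the natural logarithm. A set $H$ of edges is identified with the spanning subgraph that it forms, and $d_H(v)$ is the degree of $v$ in it. For $f,f':[k]\to\mathbb R$, we put $\ip{f}{f'}=\frac1k\sum_{c}f(c)f'(c)$. For a matrix $M$, we denote by $\|M\|_1$ the sum of the absolute values of its entries. To keep the two colorings in our argument apart, the colors in a rainbow matching problem are called \emph{labels}.

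\section{Preliminaries}\label{sec:prelim}
We need two standard facts from probability.

\begin{theorem}[Hoeffding's inequality \cite{Ho}]
Let $\zeta_1,\ldots,\zeta_N$ be independent uniformly random signs, and let $a_1,\ldots,a_N$ be real numbers, not all zero. Then, for every $\lambda>0$,
\[
\Prob\Big[\Big|\sum_j a_j\zeta_j\Big|>\lambda\Big]\le2\exp\Big(-\frac{\lambda^2}{2\sum_ja_j^2}\Big).
\]
\end{theorem}

\begin{theorem}[Lov\'asz local lemma, see \cite{AS}]
Let $A_1,\ldots,A_N$ be events such that each $A_i$ is mutually independent of the events $A_j$ with $j\notin\Gamma(i)\cup\{i\}$. Suppose that there are $p_1,\ldots,p_N\in[0,1)$ with $\Prob[A_i]\le p_i\prod_{j\in\Gamma(i)}(1-p_j)$ for all $i$. Then there is a positive probability that no $A_i$ occurs.
\end{theorem}

The rainbow matching theorem that we use is the following. A hypergraph generalization was proved by Delcourt and Postle \cite{DP}.

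\begin{theorem}[Chakraborti and Loh \cite{CL}]\label{thm:CL}
There are constants $\gamma_0,\xi>0$ with the following property for all $0<\gamma\le\gamma_0$ and all $D$. Let $\Gamma$ be a multigraph with labeled edges and maximum degree at most $D$, in which every label appears on at least $(1+\gamma^\xi)D$ edges. Assume that any two vertices are joined by at most $\gamma D$ edges, and that each vertex meets at most $\gamma D$ edges of any one label. Then some matching of $\Gamma$ contains exactly one edge of each label.
\end{theorem}

Since parallel edges are allowed, this has a fractional form.

\begin{corollary}\label{cor:frac}
For every $\eta\in(0,1)$, there exists $\beta>0$ with the following property. Let $\Gamma$ be a finite multigraph in which each edge has a label and a non-negative value. Suppose that the total value is
\begin{itemize}
\item exactly $1$ on the edges of each label,
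\item at most $1-\eta$ on the edges at each vertex,
\item at most $\beta$ on the edges between any two vertices, and
\item at most $\beta$ on the edges of any one label at any one vertex.
\end{itemize}
Then some matching of $\Gamma$ contains exactly one edge of each label.
\end{corollary}

\begin{proof}
Choose $0<\gamma\le\gamma_0$ with $(1+\gamma^\xi)(1-\eta)<1$, and let $\beta=\gamma(1-\eta)$. For a large integer $N$, replace each edge of value $y$ by $\lfloor Ny\rfloor$ copies with the same label, and let $D=\lceil(1-\eta)N\rceil$. Each label now appears at least $N-|E(\Gamma)|\ge(1+\gamma^\xi)D$ times. The maximum degree is at most $D$, and $\beta N\le\gamma D$. Thus Theorem~\ref{thm:CL} applies.
\end{proof}

As weights can be arbitrarily small, a vertex may have arbitrarily many neighbors. We therefore use the local lemma through the following discrepancy bound. It is essentially due to Harvey \cite{Ha}, and we include a proof of the form we need.

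\begin{lemma}\label{lem:disc}
There is a constant $C$ such that the following holds for all $R,S\ge2$. Let $(a_{ij})$ be a finite real matrix with $|a_{ij}|\le1$, with $\sum_j|a_{ij}|\le R$ for all $i$, and with $\sum_i|a_{ij}|\le S$ for all $j$. Then there are signs $\zeta_j$ such that $|\sum_ja_{ij}\zeta_j|\le C\sqrt{R\log(RS)}$ for all $i$.
\end{lemma}

\begin{proof}
For each row $i$ and integer $t\ge0$, let $N_{i,t}=\{j:2^{-t-1}<|a_{ij}|\le2^{-t}\}$ and $n_{i,t}=|N_{i,t}|$. Then $\sum_t2^{-t}n_{i,t}\le2R$. Put $p_t=4^{-t}/(4RS)$. For fixed $t$, a column lies in at most $2^{t+1}S$ of the sets $N_{i,t}$. Hence the sum of $p_t$ over all pairs $(i,t)$ with $j\in N_{i,t}$ is at most $1/R$ for every column $j$.

Choose the signs independently and uniformly. When $n_{i,t}>0$, let $A_{i,t}$ be the event that
\[
\Big|\sum_{j\in N_{i,t}}a_{ij}\zeta_j\Big|>2^{-t}\sqrt{2n_{i,t}\big(2n_{i,t}/R+\log(2/p_t)\big)}.
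\]
Hoeffding's inequality gives $\Prob[A_{i,t}]\le p_t\exp(-2n_{i,t}/R)$. Since $1-p\ge e^{-2p}$ for $0\le p\le1/2$, the product of $1-p_{t'}$ over the events $A_{i',t'}$ that share a sign with $A_{i,t}$ is at least $\exp(-2n_{i,t}/R)$. By the local lemma, some choice of signs avoids all these events. For this choice, using $n_{i,t}\le2^{t+1}R$, we get
\begin{align*}
\Big|\sum_ja_{ij}\zeta_j\Big|&\le\sum_{t\ge0}2^{-t}\Big(\frac{2n_{i,t}}{\sqrt R}+\sqrt{2n_{i,t}\log(2/p_t)}\Big)\\
&\le4\sqrt R+\sum_{t\ge0}2^{1-t/2}\sqrt{R\log(8\cdot4^tRS)}=O\big(\sqrt{R\log(RS)}\big).\qedhere
\end{align*}
\end{proof}

Edges of very small weight will be colored by iterated rounding, in the manner of Beck and Fiala \cite{BF} and Karp, Leighton, Rivest, Thompson, Vazirani, and Vazirani \cite{KLRTVV}.

\begin{lemma}\label{lem:round}
Let $G$ be a weighted multigraph with all weights at most $\delta$. Let $z(e,c)\ge0$ satisfy $\sum_{c\in[k]}z(e,c)=1$ for every edge $e$. Then each edge $e$ can be given a color $c$ with $z(e,c)>0$ so that, for every vertex $v$ and color $c$, the edges of color $c$ at $v$ have total weight at most $\sum_{e\ni v}w(e)z(e,c)+2\delta$.
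\end{lemma}

\begin{proof}
We modify $z$ until it is integral. Call $(e,c)$ \emph{floating} if $0<z(e,c)<1$. Let $\rho(v,c)$ be the sum of $w(e)(1-z(e,c))$ over the floating pairs $(e,c)$ with $e\ni v$, and call $(v,c)$ \emph{guarded} if $\rho(v,c)>2\delta$.

Suppose that there are $p>0$ floating pairs, involving $p'$ edges. Then $p\ge2p'$, and the sum of $1-z(e,c)$ over the floating pairs equals $p-p'$. So $\sum_{v,c}\rho(v,c)\le2\delta(p-p')$, and fewer than $p-p'$ pairs are guarded. Hence some non-zero change of the floating values preserves $\sum_cz(e,c)$ for every $e$ and $\sum_{e\ni v}w(e)z(e,c)$ for every guarded $(v,c)$. Move in this direction until another value becomes $0$ or $1$, and repeat.

The sum $\sum_{e\ni v}w(e)z(e,c)$ is unchanged until $(v,c)$ is unguarded for the first time. From then on it can grow by at most the value of $\rho(v,c)$ at that time, which is at most $2\delta$.
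\end{proof}

Finally, a crude form of Theorem~\ref{thm:degree} will take care of a few leftover edges.

\begin{proposition}\label{prop:crude}
If all weighted degrees in a weighted multigraph $G$ are at most $W$, then $\chi'_w(G)\le8W+2$.
\end{proposition}

\begin{proof}
An edge of weight more than $1/2$ meets fewer than $4W$ other such edges, so these edges can be properly colored with $\lceil4W\rceil$ colors. Color the other edges greedily with $\lceil4W\rceil$ new colors. This succeeds because, at each vertex, fewer than $2W$ colors carry weight more than $1/2$.
\end{proof}

\section{Upper bounds for the Chung--Ross conjecture}\label{sec:deduce}
In this section we assume Theorem~\ref{thm:main} and prove Theorems~\ref{thm:bins} and~\ref{thm:degree}.

\subsection{Harmonic weights}
For $x\in(0,1]$, let $\varphi(x)=1/\lfloor1/x\rfloor$. If $\lfloor1/x\rfloor=j$, then $1/(j+1)<x\le1/j$. So for every positive integer $t$,
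\begin{equation}\label{eq:phi}
x\le\varphi(x)\le\frac{t+1}{t}\,x\qquad\text{whenever }x\le1/t.
\end{equation}
The next two facts are classical \cite{BC,LL}, and we recall their short proofs.

\begin{lemma}\label{lem:pack}
Let $J\ge2$ be an integer. Any items of weights $x_1,\ldots,x_N\in(0,1]$ can be packed into at most $\frac J{J-1}\sum_i\varphi(x_i)+J$ unit bins.
\end{lemma}

\begin{proof}
For each $j<J$, pack the items with $\varphi(x_i)=1/j$ so that all bins but one contain $j$ items. The remaining items weigh at most $1/J$ each, and so can be packed with all bins but one filled to at least $1-1/J$. With at most $J$ exceptions, the sum of $\varphi$ over each bin is at least $1-1/J$.
\end{proof}

\begin{lemma}\label{lem:h}
If $x_1,\ldots,x_N>0$ have sum at most $1$, then $\sum_i\varphi(x_i)\le h$.
\end{lemma}

\begin{proof}
By induction, $1-\sum_{l<i}1/t_l=1/(t_i-1)$ for every $i$. Assume that $x_1\ge\cdots\ge x_N$. Let $i$ be the least index with $x_i\le1/t_i$, or let $i=N+1$ if there is none. For $l<i$, the items before $x_l$ leave room at most $1/(t_l-1)$, and so $\varphi(x_l)\le1/(t_l-1)$. The items $x_i,\ldots,x_N$ are each at most $1/t_i$ and have sum at most $1/(t_i-1)$. By \eqref{eq:phi}, they contribute at most
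\[
\frac{t_i+1}{t_i(t_i-1)}=\frac1{t_i-1}+\frac1{t_{i+1}-1}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm:bins} and \ref{thm:degree}}
The two theorems have the following common generalization.

\begin{proposition}\label{prop:phi}
For every $\eps>0$, there exists $\Phi_0$ such that the following holds for all $\Phi\ge\Phi_0$. If $G$ is a weighted bipartite multigraph with $\sum_{e\ni v}\varphi(w(e))\le\Phi$ for every vertex $v$, then $\chi'_w(G)\le(1+\eps)\Phi$.
\end{proposition}

\begin{proof}
We may assume that $\eps\le1$. Fix an integer $J\ge2$ with $J/(J-1)\le1+\eps/10$. Call a pair of vertices \emph{heavy} if the edges between them have total weight more than $\sqrt\Phi$. Since $w(e)\le\varphi(w(e))$, each vertex lies in at most $\sqrt\Phi$ heavy pairs.

For each heavy pair $uv$, pack the edges between $u$ and $v$ using Lemma~\ref{lem:pack}, and replace the contents of each bin by a single edge $uv$ of weight $1$. Let $H$ be the set of new edges, and let $L$ be the set of edges that were not replaced. Applying Lemma~\ref{lem:pack} also to the edges of $L$ at a vertex $v$, we obtain for large $\Phi$ that
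\[
d_H(v)+b_L(v)\le(1+\eps/10)\Phi+J(\sqrt\Phi+1)\le K,\qquad\text{where }K=\lfloor(1+\eps/3)\Phi\rfloor\ge\Phi.
\]
In particular, $H$ is bipartite with maximum degree at most $K$, so K\H{o}nig's theorem gives it a proper edge-coloring with $K$ colors. By Theorem~\ref{thm:main}, $H\cup L$ has a feasible coloring with at most $(1+\eps/3)K\le(1+\eps)\Phi$ colors. Giving each replaced edge the color of the edge that replaced it yields a feasible coloring of $G$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:bins}}]
Apply Lemma~\ref{lem:h} to each of the $m$ bins at a vertex. This shows that Proposition~\ref{prop:phi} applies with $\Phi=hm$, and we use it with $\eps/h$ in place of $\eps$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:degree}}]
Taking $t=1$ in \eqref{eq:phi} gives $\varphi(x)\le2x$. So Proposition~\ref{prop:phi} applies with $\Phi=2n$, and we use it with $\eps/2$ in place of $\eps$.
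\end{proof}

\noindent\textbf{Remark on non-bipartite multigraphs.} Bipartiteness was used only to color $H$. If we use Shannon's theorem \cite{Sh} instead and enlarge $K$ by a factor of $3/2$, we get $\chi'_w(G)\le(3+o(1))n$ for every weighted multigraph with weighted degrees at most $n$. This is asymptotically tight, as shown by a triangle with $n-1$ parallel edges of weight $n/(2n-2)$ on each side.

\section{Feasible colorings with light parallel classes}\label{sec:main}
We now prove Theorem~\ref{thm:main}. The first three subsections deduce it from the lemma below, which is proved in Subsection~\ref{sec:mix}.

Let $B\ge1$. A \emph{$(k,B)$-system} consists of the following data.
\begin{itemize}
\item A finite multigraph $H^+$ that has a proper edge-coloring with $k$ colors, and a set $V$ of its vertices, each of degree exactly $k$. Every other vertex has degree $1$ and is attached to $V$ by an edge that we call \emph{pendant}.
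\item A finite set of \emph{types}, each located at a vertex of $V$. A type $x$ at $v$ has a function $f_x$ from the $k$ edges at $v$ to $[0,B]$, which has average $1$ and vanishes on non-pendant edges.
\item A symmetric non-negative function $\omega$ on pairs of types such that, for all $u,v\in V$,
\begin{equation}\label{eq:omega}
\sum_{x\text{ at }u}\ \sum_y\omega(x,y)\le Bk\qquad\text{and}\qquad\sum_{x\text{ at }u}\ \sum_{y\text{ at }v}\omega(x,y)\le B\sqrt k.
\end{equation}
\end{itemize}
In a proper edge-coloring of $H^+$ with color set $[k]$, each $v\in V$ meets exactly one edge of each color $c$. For a type $x$ at $v$, we write $f_x(c)$ for the value of $f_x$ on this edge.

\begin{lemma}\label{lem:mix}
For every $B\ge1$, there exists $k_0$ such that the following holds for all even $k\ge k_0$. In every $(k,B)$-system, $H^+$ has a proper edge-coloring with color set $[k]$ in which every type $x$ satisfies
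\begin{enumerate}[label={\bfseries A\arabic*}]
\item\label{A1} $\big|\sum_y\omega(x,y)(f_y(c)-1)\big|\le k^{9/10}$ for every $c\in[k]$, and
\item\label{A2} $\sum_y\omega(x,y)\big(\ip{f_x}{f_y}-1\big)^2\le k^{9/10}$.
\end{enumerate}
\end{lemma}

\subsection{Coloring procedure}
Let $G$, $H$, $L$, and $K$ be as in Theorem~\ref{thm:main}. Fix $0<\delta\le\min\{\eps/9,1/8\}$ such that $1/\delta$ is an integer, and assume that $K$ is sufficiently large in terms of $\delta$. Choose an even integer $k$ with $(1+7\delta)K\le k\le(1+8\delta)K$, so that $k\le2K$, and put
\[
q=\lceil\delta K\rceil,\qquad q'=\lceil\delta^3K\rceil,\qquad B=2\delta^{-2},\qquad\theta=k^{-1/40}.
\]
An edge of $L$ is \emph{large} if its weight exceeds $\delta$, and \emph{small} otherwise. Its \emph{demand} $\sigma(e)$ is $1$ if it is large and $w(e)$ if it is small.

\begin{enumerate}[leftmargin=*,label={\bfseries Step~\arabic*}]
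\item\label{step1} We do the following at each vertex $v$. Pack the edges of $L$ at $v$ into $b_L(v)$ bins, called the \emph{original} bins. List the large edges at $v$ in order of non-increasing weight, and cut the list into consecutive groups $X_1,\ldots,X_r$ of size $q$, where the last group may be smaller.

Each group receives $q+q'$ \emph{slots}, and each slot has a capacity and lies in a bin at $v$. For $i\ge2$, each edge of $X_{i-1}$ provides a slot for $X_i$, which lies in the bin of that edge and has its weight as capacity. The other $q'$ slots of $X_i$, and all slots of $X_1$, have capacity $1$ and each lie in a new bin of their own. Thus every edge of a group fits into every slot of that group.

Each bin also receives an \emph{allowance} for small edges. An original bin whose small edges have total weight $s$ gets allowance $\max\{s-2\delta,0\}$. We add $4q$ new bins with allowance $1-2\delta$ and no slots. All other bins have allowance $0$. Finally, we add empty bins until $v$ has exactly $k-d_H(v)$ bins.

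\item\label{step2} We form $H^+$ from $H$ by attaching to each $v\in V=V(G)$ one pendant edge for each of its bins. There is one type at $v$ for each of its groups, and one more for its small edges. So each edge of $L$ has one type at each endpoint. Let $\omega(x,y)$ be the total demand of the edges whose two types are $x$ and $y$, and let $D_x=\sum_y\omega(x,y)$.

For a type $x$ at $v$, define its \emph{supply} $a_x$ on the edges of $H^+$ at $v$ as follows. On an edge of $H$ it is $0$. On the pendant edge of a bin, it is the number of slots of $x$ in that bin if $x$ is a group, and the allowance of that bin otherwise. Let $A_x$ be the total supply, and let $f_x=ka_x/A_x$.

We color $H^+$ using Lemma~\ref{lem:mix}. This fixes the colors of the edges of $H$ and of all bins. We write $a_x(c)=A_xf_x(c)/k$.

\item\label{step3} An edge $e\in L$ with types $x$ and $y$ is \emph{exceptional} if $\ip{f_x}{f_y}<1-\theta$, and \emph{ordinary} otherwise. For an ordinary edge, we define
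\[
z(e,c)=\frac{f_x(c)f_y(c)}{k\ip{f_x}{f_y}},\qquad\text{so that}\qquad\sum_{c\in[k]}z(e,c)=1\quad\text{and}\quad z(e,c)\le\frac{2B^2}k.
\]

\item\label{step4} To each ordinary large edge we assign one slot of each of its two types, in such a way that these two slots lie in bins of the same color and no slot is used twice. The edge receives that color.

\item\label{step5} We color the ordinary small edges by applying Lemma~\ref{lem:round} to $z$.

\item\label{step6} We color the exceptional edges with colors outside $[k]$, using Proposition~\ref{prop:crude}.
\end{enumerate}

\subsection{Intuitive analysis}
This subsection is motivation only and is not used in the proof. Imagine that the bins at different vertices were colored by independent random permutations. Each $f_y(c)$ would then have mean $1$, and we would expect $\ip{f_x}{f_y}\approx1$, so few edges would be exceptional. By hypothesis (iii), no single neighbor accounts for a noticeable part of the demand of a type $x$. So the demand that $z$ places on the supply of $x$ in color $c$ should be about
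\[
\frac{f_x(c)}k\sum_y\omega(x,y)f_y(c)\approx\frac{f_x(c)D_x}k=\frac{D_x}{A_x}\,a_x(c).
\]
The extra bins keep $D_x/A_x$ bounded away from $1$, and this is the slack that the rainbow matching theorem needs in \ref{step4}.

We cannot really use independent permutations, since an edge of $H$ must have the same color at both ends. However, the estimates above use only averages over the neighbors of a vertex, and these are what \ref{A1} and \ref{A2} provide. They are attainable because a Kempe change in $H^+$, however long its chain, recolors at most two bins.

\subsection{Formal analysis}
We first check that \ref{step1} and \ref{step2} can be carried out.

\begin{observation}\label{obs}
Before the empty bins are added, each vertex $v$ has at most $k-d_H(v)$ bins. The data in \ref{step2} form a $(k,B)$-system, and every type $x$ satisfies
\begin{equation}\label{eq:slack}
A_x\ge\delta K\qquad\text{and}\qquad D_x\le(1-\delta^3/2)A_x.
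\end{equation}
\end{observation}

\begin{proof}
The edges of $L$ at $v$ have total weight at most $b_L(v)\le K$. So at most $K/\delta$ of them are large, and $r\le\delta^{-2}$. The number of new bins is therefore at most $5q+\delta^{-2}q'\le7\delta K$, and the first assertion follows from (ii). Every vertex of $V$ now has degree $k$ in $H^+$. The coloring in (i) extends to a proper edge-coloring of $H^+$ with $k$ colors, by placing the colors missing at each vertex on its pendant edges.

If $x$ is a group, then $A_x=q+q'$ and $D_x\le q$. Otherwise,
\[
A_x\ge D_x-2\delta K+4q(1-2\delta)\ge D_x+\delta K.
\]
In both cases $\delta K\le A_x\le k\le2K$ and $A_x-D_x\ge\delta^3K$, which gives \eqref{eq:slack}. A bin has at most $1/\delta$ slots, so $a_x\le1/\delta$ and $f_x\le k/(\delta^2K)\le B$. Finally, $\sigma(e)\le w(e)/\delta$ for every $e\in L$. By (ii) and (iii), the two sums in \eqref{eq:omega} are thus at most $K/\delta\le Bk$ and $\sqrt K/\delta\le B\sqrt k$.
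\end{proof}

The next lemma shows that $z$ leaves a fixed fraction of every supply unused.

\begin{lemma}\label{lem:load}
For every type $x$ and color $c\in[k]$, we have $\sum_e\sigma(e)z(e,c)\le(1-\delta^3/3)\,a_x(c)$, where the sum is over the ordinary edges that have $x$ as a type.
\end{lemma}

\begin{proof}
By the definition of an ordinary edge and \ref{A1}, the sum is at most
\[
\frac{f_x(c)}{(1-\theta)k}\sum_y\omega(x,y)f_y(c)\le\frac{a_x(c)}{1-\theta}\cdot\frac{D_x+k^{9/10}}{A_x}.
\]
Now apply \eqref{eq:slack}, noting that $\theta$ and $k^{9/10}/(\delta K)$ tend to $0$ as $K\to\infty$.
\end{proof}

\begin{lemma}\label{lem:slots}
The assignment required in \ref{step4} exists.
\end{lemma}

\begin{proof}
We define a multigraph $\Gamma$ whose vertices are the slots. Let $e$ be an ordinary large edge with types $x$ and $y$, and let $c$ be a color. Join each of the $a_x(c)$ slots of $x$ in a bin of color $c$ to each of the $a_y(c)$ slots of $y$ in a bin of color $c$, by an edge with label $e$ and value $z(e,c)/(a_x(c)a_y(c))$. The assignment we want is precisely a matching of $\Gamma$ with one edge of each label.

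Each label $e$ has total value $\sum_cz(e,c)=1$. At a slot of $x$ in a bin of color $c$, a label $e$ of type $x$ has total value $z(e,c)/a_x(c)\le2B^2/k$, and no other labels appear. Summing over $e$ and using Lemma~\ref{lem:load}, the total value at the slot is at most $1-\delta^3/3$. A slot of $x$ and a slot of $y$ are joined by at most $\omega(x,y)\le B\sqrt k$ edges, whose total value is at most $2B^3/\sqrt k$. Since $k$ is large in terms of $\delta$, Corollary~\ref{cor:frac} applies with $\eta=\delta^3/3$.
\end{proof}

\begin{proof}[{\bf Completing the proof of Theorem \ref{thm:main}}]
We first check feasibility. The colors outside $[k]$ are handled by Proposition~\ref{prop:crude}, so fix a vertex $v$ and a color $c\in[k]$. Suppose that $c$ appears on an edge of $H$ at $v$. Then it appears on only one such edge, and every type at $v$ has supply $0$ in color $c$. Hence no edge of $L$ at $v$ has color $c$.

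Otherwise, $c$ is the color of a bin at $v$. Let $\kappa\le1$ be the total capacity of its slots, and let $\alpha$ be its allowance. The large edges of color $c$ at $v$ occupy distinct slots of this bin, so they weigh at most $\kappa$ in total. If $\alpha=0$, then $z(e,c)=0$ for all ordinary small edges at $v$, and none of them gets color $c$. If $\alpha>0$, then the small edges of color $c$ at $v$ weigh at most $\alpha+2\delta$ in total, by Lemmas~\ref{lem:round} and~\ref{lem:load}. In this case $\kappa+\alpha+2\delta\le1$ by the construction in \ref{step1}. So the coloring is feasible.

It remains to count the colors. By \ref{A2}, the exceptional edges of any given type have total demand at most $k^{9/10}/\theta^2=k^{19/20}$. There are at most $\delta^{-2}+1$ types at a vertex, and $w(e)\le\sigma(e)$ for all $e\in L$. Thus \ref{step6} uses at most $8(\delta^{-2}+1)k^{19/20}+2\le\delta K$ colors. In total we use at most $k+\delta K\le(1+9\delta)K\le(1+\eps)K$ colors.
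\end{proof}

\subsection{Mixing by Kempe changes}\label{sec:mix}
In this subsection, we prove Lemma~\ref{lem:mix}. We will repeatedly even out two colors against each other, much as edges are paired up and split with the local lemma in the degree reduction of \cite{CL}. We begin by fixing the order in which pairs of colors are treated.

For a partition $\pi$ of $[k]$ into pairs, let $P_\pi$ be the $k\times k$ matrix that replaces the two coordinates in each pair by their average. It is doubly stochastic.

\begin{lemma}\label{lem:schedule}
Let $k$ be even and let $T=\lceil5\log_2k\rceil$. There are partitions $\pi_1,\ldots,\pi_T$ of $[k]$ into pairs such that $P=P_{\pi_T}\cdots P_{\pi_1}$ satisfies $\|Pg\|_\infty\le\|g\|_\infty/k$ for every $g\in\mathbb R^k$ with coordinate sum $0$.
\end{lemma}

\begin{proof}
Let $g$ have coordinate sum $0$, let $\pi$ be uniformly random, and write $\pi(c)$ for the partner of $c$. Then $\E\,g(\pi(c))=-g(c)/(k-1)$, and so
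\[
\E\|P_\pi g\|_2^2=\frac12\|g\|_2^2+\frac12\sum_cg(c)\,\E\,g(\pi(c))\le\frac12\|g\|_2^2.
\]
Choose $\pi_1,\ldots,\pi_T$ independently, and let $u_1,\ldots,u_{k-1}$ be an orthonormal basis of the vectors with coordinate sum $0$. Each $P_\pi$ preserves this subspace, so $\E\sum_i\|Pu_i\|_2^2\le k2^{-T}\le k^{-4}$. For an outcome in which this sum is at most $k^{-4}$, we have $\|Pg\|_2\le k^{-2}\|g\|_2\le\|g\|_\infty/k$.
\end{proof}

\begin{proof}[{\bf Proof of Lemma \ref{lem:mix}}]
Given a proper edge-coloring of $H^+$ with color set $[k]$, let $g_y(c)=f_y(c)-1$ for each type $y$. Then $|g_y(c)|\le B$ and $\sum_cg_y(c)=0$. For each type $x$, we track the vector $\ell_x$ and the symmetric matrix $M_x$ given by
\[
\ell_x(c)=\sum_y\omega(x,y)g_y(c)\qquad\text{and}\qquad M_x(c,c')=\sum_y\omega(x,y)g_y(c)g_y(c').
\]
By \eqref{eq:omega}, all entries of $M_x$ have absolute value at most $B^3k$.

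\begin{claim}\label{clm:swap}
Let $a,b\in[k]$ be distinct. The edges colored $a$ or $b$ can be properly recolored with these two colors so that the following hold for every type $x$.
\begin{itemize}
\item The new values of $\ell_x(a)$ and $\ell_x(b)$ are within $k^{4/5}$ of the average of their old values.
\item For every $c\notin\{a,b\}$, the new values of $M_x(a,c)$ and $M_x(b,c)$ are within $k^{4/5}$ of the average of their old values.
\end{itemize}
\end{claim}

\begin{proof}
The edges colored $a$ or $b$ form vertex-disjoint paths and cycles, which we call \emph{chains}. Every vertex of $V$ lies on exactly one chain and has degree $2$ in it. For each chain $Q$ we will choose a sign $\zeta_Q$, and we exchange $a$ and $b$ on $Q$ when $\zeta_Q=-1$. The coloring stays proper for any choice of signs.

Let $\Delta_y=(g_y(a)-g_y(b))/2$, computed in the old coloring, so that $|\Delta_y|\le B/2$. If $y$ is located on $Q$, then the new values of $g_y(a)$ and $g_y(b)$ are their old average plus $\zeta_Q\Delta_y$ and minus $\zeta_Q\Delta_y$, respectively. Introduce an extra symbol $0$ with $g_y(0)=1$. Consider the matrix with one column for each chain $Q$, one row for each pair $(x,c)$ with $c\in\{0\}\cup([k]\setminus\{a,b\})$, and entries
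\[
F_{(x,c),Q}=\sum_{y\text{ on }Q}\omega(x,y)\,\Delta_y\,g_y(c).
\]
We need signs such that $|\sum_QF_{(x,c),Q}\,\zeta_Q|\le k^{4/5}$ for every row.

Since $f_y$ vanishes on non-pendant edges, $\Delta_y=0$ unless the vertex of $y$ meets a pendant edge colored $a$ or $b$. A chain contains at most two pendant edges, so the types at no more than two vertices contribute to each column. By \eqref{eq:omega}, every entry of $F$ therefore has absolute value at most $2\cdot B\sqrt k\cdot B^2/2=B^3\sqrt k$. In the same way, the absolute values in a column sum to at most $k\cdot2\cdot Bk\cdot B^2/2=B^3k^2$, and those in a row sum to at most $B^3k$. Apply Lemma~\ref{lem:disc} to $F/(B^3\sqrt k)$ with $R=k^{1/2}$ and $S=k^{3/2}$. This gives signs for which every row has discrepancy at most $CB^3k^{3/4}\sqrt{2\log k}$, which is at most $k^{4/5}$ for large $k$.
\end{proof}

Take $\pi_1,\ldots,\pi_T$ and $P$ from Lemma~\ref{lem:schedule}, and start with any proper edge-coloring of $H^+$ with color set $[k]$. In round $i\in[T]$, apply Claim~\ref{clm:swap} to the pairs of $\pi_i$, one after another. A superscript $(i)$ will refer to the coloring after round $i$. We show that the final coloring has the required properties.

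During a round, each coordinate of $\ell_x$ is affected by only one application of the claim. Hence $\|\ell_x^{(i)}-P_{\pi_i}\ell_x^{(i-1)}\|_\infty\le k^{4/5}$. Averaging does not increase the maximum norm, so
\[
\|\ell_x^{(T)}\|_\infty\le\sum_y\omega(x,y)\|Pg_y^{(0)}\|_\infty+Tk^{4/5}\le B^2+Tk^{4/5}\le k^{9/10}.
\]
This is \ref{A1}.

For \ref{A2}, let $E_i=M_x^{(i)}-P_{\pi_i}M_x^{(i-1)}P_{\pi_i}^{\mathsf T}$. If $c$ and $c'$ lie in different pairs of $\pi_i$, then the $2\times2$ block of $M_x$ indexed by these two pairs is affected by exactly two applications of the claim in round $i$. One averages its rows and the other averages its columns, each with error at most $k^{4/5}$. So $|E_i(c,c')|\le2k^{4/5}$. The other $2k$ entries of $E_i$ have absolute value at most $2B^3k$. Therefore
\[
\|E_i\|_1\le2k^{14/5}+4B^3k^2\le3k^{14/5}.
\]
Moreover, $PM_x^{(0)}P^{\mathsf T}=\sum_y\omega(x,y)(Pg_y^{(0)})(Pg_y^{(0)})^{\mathsf T}$ has entries of absolute value at most $Bk(B/k)^2$. Multiplying on either side by a doubly stochastic matrix does not increase $\|\cdot\|_1$, and so $\|M_x^{(T)}\|_1\le B^3k+3Tk^{14/5}$.

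Since $g_x$ and $g_y$ have sum $0$, we have $\ip{f_x}{f_y}-1=\ip{g_x}{g_y}$. In the final coloring, it follows that
\begin{align*}
\sum_y\omega(x,y)\big(\ip{f_x}{f_y}-1\big)^2&=\frac1{k^2}\sum_{c,c'}g_x(c)g_x(c')M_x^{(T)}(c,c')\\
&\le\frac{B^2}{k^2}\big(B^3k+3Tk^{14/5}\big)\le k^{9/10}
\end{align*}
for large $k$. This is \ref{A2}, which completes the proof of Lemma~\ref{lem:mix}, and with it that of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
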